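# Complementation and Separation for Unambiguous Register Automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** Register automata, or equivalently orbit-finite nominal automata, are the standard finite-state model for languages of data words. The nondeterministic model is not closed under complement, and its inclusion problem is undecidable. Better behaved classes arise by restricting either memory, as in automata with name allocation, or control, as in unambiguous automata. In 2015, Colcombet stated two basic properties of unambiguous register automata: they are closed under complement, and they separate any two disjoint languages of nondeterministic register automata. Both statements have remained conjectures. We prove them for names with equality, for any number of registers, and in the presence of guessing. In both cases we construct a deterministic two-way machine that visits each input position a bounded number of times. The results carry over to data trees of bounded Strahler number.

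**Keywords.** Data languages, register automata, nominal automata, unambiguity, complementation, separation

## 1 Introduction

Infinite alphabets model data such as process identifiers, nonces, and attribute values in XML documents. The reference automaton model over such alphabets is the nondeterministic register automaton [10, 11], which coincides with the nondeterministic orbit-finite automaton of nominal automata theory [4]. Over finite alphabets, one checks a system against a specification by complementing the specification. For register automata this method breaks down: complements need not exist, and inclusion is undecidable [14].

Two restrictions restore decidability without bounding the number of registers. Automata with *name allocation* [18], extended to data trees by Prucker and Schröder [17], keep full nondeterminism but may lose register contents. Their inclusion problem reduces to one over finitely many names. However, read as register automata, they still cannot be complemented, as the language 'some letter occurs twice' shows. *Unambiguous* register automata keep reliable registers but have at most one accepting run on each input. Colcombet [7] stated that this class is closed under complement and that it separates disjoint nondeterministic languages. To our knowledge no proof of either statement has appeared, and it was not even known whether the complement of an unambiguous language has a nondeterministic automaton. Piórkowski [15] records separation as an open conjecture. We prove both statements.

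**Theorem 1.1.** *The following hold effectively for register automata with guessing over names with equality.*

1. *The complement of the language of an unambiguous automaton is accepted by an unambiguous automaton.*
2. *If $A$ and $A'$ are nondeterministic automata with disjoint languages, then there is a language $L\supseteq L(A)$, disjoint from $L(A')$, such that $L$ and its complement are accepted by unambiguous automata.*

The proof follows two automata on the same word while tracking boundedly many names at each position. If some name can be carried along an interval without ever being shared with the other automaton, then this gives a way for one automaton to wait for the other. Otherwise the interval can be cut at places where fewer kinds of state matter. The hard case arises when waiting is possible but the automata are forced to share a name before either can start to wait. Here we use each automaton to find the shared names of the other. One direction of this mutual recursion returns a number of names that depends only on the number of registers, and this keeps the recursion bounded.

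**Related Work.** Klin, Lasota and Toruńczyk [12] proved an earlier conjecture of Colcombet: if a language and its complement have automata *without* guessing, then the language is deterministic. Inclusion in unambiguous register automata has been shown decidable, in various settings, by methods that avoid complementation [2, 3, 8, 13]. Yaghoubi, Bojańczyk, Lopez and Stefański [20] evaluate an unambiguous register automaton by a two-party protocol across a single split of the input, using a variant of the sunflower lemma. Their elimination of unknown names, like the classical argument of Aho, Ullman and Yannakakis [1], is the closest precursor of our Lemma 4.1. Our problem is to handle all splits at once with a bound independent of the length of the word. Cutting a word into maximal intervals crossed by a path is in the spirit of factorization forests [19] and their use for pathwidth [5]. Crossing sequences for bounded-visit machines go back to Hennie [9].

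## 2 Preliminaries

**Nominal sets.** Fix a countably infinite set $\mathbb A$ of *names*; see [16] for background. We only need orbit-finite *strong* nominal sets. An element of such a set consists of a *label*, from a finite set, and a tuple of distinct names whose length is determined by the label. The positions of the tuple are called *registers*. An *equivariant* relation is one that is invariant under permutations of $\mathbb A$. It is specified by finitely many equality patterns.

**Register automata.** A *register automaton* consists of an alphabet and a set of states, both as above, together with an equivariant transition relation and equivariant sets of initial and final states. A transition may *guess*, that is, store a name that occurs neither in the source state nor in the letter. The automaton is *unambiguous* if each word has at most one accepting sequence of states.

**Example 2.1.** The language 'the last letter has occurred before' has an unambiguous automaton without guessing, which picks the previous occurrence of the last letter. Its complement has an unambiguous automaton that guesses the last letter at the start, but has no automaton without guessing [11]. Guessing is thus necessary in Theorem 1.1.

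**Bounded-visit machines.** A *machine* is a deterministic one-tape Turing machine whose control states and tape symbols form orbit-finite strong nominal sets and whose transition function is equivariant. It starts on a left end marker, stays on the input, and halts by moving off the right end marker with an output bit. We require a constant bound on the number of visits to each cell. Thus a machine stores boundedly many names per cell, and can copy and compare them.

**Lemma 2.2.** *The language of a machine and its complement are accepted by unambiguous register automata.*

*Proof.* At each boundary between cells, the automaton guesses the list of control states in which the head crosses that boundary. For each cell it replays the visits in order, starting from the input letter, and checks that they use up the two adjacent lists exactly. By induction on time, the actual computation follows any guess that passes these checks. When it halts, it has exhausted the last list, and hence, going leftwards, all lists. So every word has exactly one consistent guess, which also determines the output. ∎

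## 3 Blocks and Oracles

Our machines hold finite descriptions of supersets of the runs of two automata, and refine them by asking about a few names at a time. We now set this up in a form that permits grouping long factors of the input into single letters.

**States, patterns and boxes.** From now on, a *state* is a label with a tuple of names, repetitions allowed. An *edge* is a pair of states. The *type* $\mathrm{tp}(p,p')$ records the two labels and which registers of $p$ hold the same name as which registers of $p'$. We write its arguments in either order. Two states *meet within* $S\subseteq\mathbb A$ if all their common names lie in $S$. Two edges meet within $S$ if their sources do and their targets do.

A *pattern* $P$ is a label together with names for some of its registers, which are called *pinned*. Its *rank* is the number of unpinned registers. A state *matches* $P$ if it agrees with $P$ on the label and the pinned registers. We write $\mathrm{tp}(P,p')$ and $\mathrm{tp}(P,P')$ for the types obtained by filling unpinned registers with fresh names. The *$S$-pattern* of a state pins exactly the registers holding names in $S$. If two states meet within $S$, then their type is that of their $S$-patterns. To *refine $P$ by* a finite set $D$ is to replace it with all patterns obtained by pinning one more register to a name in $D$.

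A set of states or of edges is a *box over* a finite set $T$ if membership is unaffected by replacing a name outside $T$, in any one register, with another name outside $T$. A box has a finite description that uses only names in $T$.

There are always two *sides*, called $X$ and $Y$.

**Definition 3.1 (Blocks).** A *block* has finite sets of labels for each side at its left and right ends, a relation $h$ from types at the left end to types at the right end, and an *oracle*. Queried with a finite set $S$, the oracle answers with a finite set $S^+\supseteq S$ and boxes $X(S)$ and $Y(S)$ of edges over $S^+$ such that:

> **(O)** If $(p,q)\in X(S)$ and $(p',q')\in Y(S)$ meet within $S$, then $h$ relates $\mathrm{tp}(p,p')$ to $\mathrm{tp}(q,q')$.

A *start block* has just one state per side, without registers, at its left end. *End blocks* are defined dually.

**Definition 3.2 (Instances).** An *instance* is a sequence of blocks with matching ends that begins with a start block, together with *gates* as follows. Call the right ends of the blocks *cuts*. For each side, the cuts are divided into intervals called *zones*. The zones of $Y$ are single cuts. Each zone has a gate, which is a finite set of patterns, each located at a cut of the zone.

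A *run* of a side is a sequence of states, beginning with the start state and with one state at each cut, that matches some pattern of the gate in each complete zone. It *survives* if it obeys all answers given so far. A type at a cut is *good* if it is reachable from the start type through the relations $h$.

A side has *measure* $(r,n)$ if all patterns in its gates have rank at most $r$, and each gate has at most $n$ patterns of rank $r$.

The *trivial gates* list all labels, with nothing pinned, at each cut. The *parameters* of an instance are a bound $k$ on the number of registers, a bound on the number of labels, a bound $\ell$ on zone lengths and gate sizes, and a computable monotone function $f$ with $|S^+|\le f(|S|)$. *Bounded* always means bounded by a number computable from the parameters. In particular, bounds do not depend on the number of blocks.

**Procedures.** A *procedure* is a machine whose cells are the blocks of an instance. At a block it can read $h$ and the gates, and query the oracle. Its memory per cell, number of visits per cell and query sizes must be bounded. We use three facts without further comment.

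- If each oracle is computed by a procedure on its own interval of cells, then a procedure on the blocks yields a procedure on the underlying cells.
- Boundedly many procedures can run side by side on separate tracks. A suspended procedure leaves its control state in the cell where it stopped. Choices among stored names are made in the order of storage.
- For any chosen family of recorded answers, the states reached at a cut by runs obeying these answers form a box over boundedly many names. With one extra bit recording whether the current gate has been passed, this box is determined by the box at the previous cut and by local data. A procedure keeps it up to date by recomputing it whenever the head moves right. The set of good types is maintained likewise.

We often run procedures on auxiliary instances. Their queries are passed on to the original oracles. Gates, start blocks and other restrictions introduced for an auxiliary instance apply only to that instance.

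We consider two tasks. The first is the one we need in the end.

**Definition 3.3 (Separation).** Given an instance that ends in an end block and whose end type is not good, a *separation procedure* makes queries until one of the sides has no surviving run.

The second task is an online version that makes the induction go through.

**Definition 3.4 (Escort).** One side is designated the *guide*. Blocks arrive one at a time, and each gate arrives when its zone is complete. At the current cut, the procedure can query a *filter*, which answers a finite set $S$ with a box $V(S)$ of guide states over a superset of $S$. While the cut is current, the environment may shrink $V(S)$, and then notifies the procedure. For each $S$, the number of names involved and the number of changes are at most $f(|S|)$. Surviving runs of the guide must obey the answers of the filters.

After each new block and each change, an *escort procedure* must come to rest. By then it must either have correctly declared that no run of the guide survives, in which case the guide is *extinct*, or have ensured:

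> **(E)** For the last state $p$ of each surviving run of the other side, there are a set $S$ queried at the current filter and a state $p'\in V(S)$ such that $p$ and $p'$ meet within $S$ and their type is good.

We call $p'$ a *partner* of $p$. It need not lie on a run. Filters express that some guide states will turn out to have no future.

**Theorem 3.5.** *For all parameters and measures, one can construct a separation procedure, and an escort procedure for either choice of guide.*

The proof occupies Sections 4 to 6.

## 4 Combining Procedures

**Lemma 4.1.** *A bounded number of consecutive blocks form a block whose relation is the composite of their relations. Its answers consist of the end-to-end edges of the paths that obey the answers to boundedly many queries to the given blocks.*

*Proof.* It suffices to treat two blocks. Given $S$, put $S_0=S$. For $t=0,\dots,k$, query both blocks with $S_t$, and let $S_{t+1}$ be the union of the two sets returned. The end-to-end edges of paths obeying all these answers form boxes over $S_{k+1}$.

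To check (O), let $p_0p_1p_2$ and $p_0'p_1'p_2'$ be such paths on the two sides, meeting within $S$ at both ends. As $p_1$ holds at most $k$ names, there is $t\le k$ such that it holds no name in $S_{t+1}\setminus S_t$. Replace the names of $p_1'$ outside $S_{t+1}$ with fresh ones. The new path still obeys the answers to $S_t$, and it meets the first path within $S_t$ everywhere. Now apply (O) twice. ∎

**Lemma 4.2.** *Theorem 3.5 holds for instances of bounded length, and for instances in which some side has measure $(0,n)$.*

*Proof.* Let $Z$ be that side. Regard the left end of the start block as a zone whose gate is the start state. For instances of bounded length, use this zone only.

For any cuts $a,b$ in two consecutive zones of $Z$, query the composite block from $a$ to $b$ with the names pinned in the two gates. Take a surviving run on each side, and choose in each zone a cut where the run of $Z$ matches the gate. At these cuts, all names of that run are pinned. By (O) and induction, the two runs have a good type at all these cuts. Treating the right end of an end block as a further zone gives separation.

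For escort, consider the last zone that ends before the current cut $j$. For each cut $a$ in it, let $S_0$ be the set of names pinned in its gate. For $t=0,\dots,k$, query the composite from $a$ to $j$ and the filter with $S_t$, and let $S_{t+1}$ collect the names in the answers. If $V(S_t)$ changes, recompute $S_{t+1},\dots,S_{k+1}$ and query the new sets. By induction on $t$, this happens boundedly often.

If no guide run survives, declare extinction. Otherwise fix one, ending in $p''$, and a surviving run of the other side, ending in $p$. They have a good type at some $a$, where they meet within $S_0$. Choose $t$ such that $p$ holds no name in $S_{t+1}\setminus S_t$. Replacing the names of $p''$ outside $S_{t+1}$ with fresh ones yields, by (O), a partner of $p$ in $V(S_t)$. ∎

The next two lemmas share a construction. For a finite set $T$ and $T$-patterns $P,P'$ of the two sides, define a start block as follows. Its relation leads only to $\mathrm{tp}(P,P')$. It answers $S$ with the edges to those states matching $P$, respectively $P'$, whose unpinned registers hold no name in $T\cup S$. Two such states that meet within $S$ also meet within $T$, so (O) holds. End blocks are defined dually. A procedure *touches* the names in its queries to these blocks.

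Given a set $S$, we build a *tree* of sets with root $S$. At a node $T$, we run one procedure for each relevant choice of $T$-patterns. The children of $T$ are the sets $T\cup\{a\}$ with $a\notin T$ touched by one of these procedures. We stop at depth $4k$, so the size of the tree is bounded in terms of $|S|$. The tree has the following property.

> **(∗)** For any four states, there is a node $T$ at which no procedure touches any of their names outside $T$.

Indeed, descend from the root as long as such a name is touched. This adds one of at most $4k$ names in each step.

**Lemma 4.3 (Grouping).** *Suppose that a sequence of blocks with gates has a separation procedure whenever a start block and an end block are attached. Then the sequence forms a block whose relation is the composite relation. Its oracle is computed by a procedure, and its answers contain the end-to-end edges of all surviving runs.*

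*Proof.* Given $S$, build the tree. At node $T$, run the separation procedure for every choice of $T$-patterns at the two ends whose types are unrelated. Answer with the end-to-end edges of the runs that obey all answers obtained from the sequence in this process, and any answers that are part of the instance. These edges form boxes over a set whose size is bounded in terms of $|S|$.

Suppose that two of these edges, one from each side, meet within $S$ and have unrelated types. Choose $T$ by (∗) for their four end states. Then both runs survive in the procedure for their $T$-patterns, a contradiction. ∎

**Lemma 4.4 (Handover).** *Let $s$ be a cut, and let $\Pi$ be an escort procedure for the blocks up to $s$. Suppose that, for every start block ending at $s$, there is an escort procedure for that block followed by the blocks after $s$. Then there is an escort procedure for the whole instance.*

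*Proof.* We keep $\Pi$ at $s$ and simulate its filter. When it queries $S$, we build the tree with root $S$. At node $T$, we run an escort procedure for each pair of $T$-patterns at $s$. These *inner* procedures are fed all blocks after $s$ and use the actual filter at the current cut. The tree grows as they touch more names. A new inner procedure starts at $s$ and catches up, using trivial filters on the way. An inner procedure that declares extinction is stopped.

Let $V(S)$ contain all guide states at $s$, with the following exceptions. For each stopped procedure, at a node $T$, we exclude the states that have its guide pattern as their $T$-pattern and hold no name outside $T$ that it has touched. Then $V(S)$ is a box that only shrinks, and its numbers of names and of changes are bounded in terms of $|S|$. Surviving guide runs pass through $V(S)$, since an excluded state would give a surviving guide run in a stopped procedure. So if $\Pi$ declares extinction, we may do so too.

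Otherwise, suppose that all procedures are at rest. Take a surviving run of the other side, with state $p$ at $s$. By (E) for $\Pi$, it has a partner $p'\in V(S)$ for some $S$. Choose $T$ by (∗) for $p$ and $p'$, and consider the inner procedure for their $T$-patterns. It has not been stopped, because $p'\in V(S)$. The rest of the run survives in it, so the last state of the run has a partner there. The start block of this inner procedure leads only to the good type $\mathrm{tp}(p,p')$. Hence this partner also witnesses (E) for the whole instance.

The head travels between $s$ and the current cut only when $\Pi$ makes a query, a tree grows, or an inner procedure stops. These events are bounded in number, as are the inner procedures. ∎

Apart from the work of $\Pi$, this construction only visits cells from $s$ onwards. We may therefore abandon the inner procedures, let $\Pi$ advance, and repeat the construction at a later cut, provided that each block lies in boundedly many of the intervals used.

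**Remark 4.5 (Margins and delays).** Ignoring a gate only adds runs. Boundedly many blocks at either end of an instance can be absorbed into the start or end block by Lemma 4.1; while initial blocks are still arriving, Lemma 4.2 provides an escort. By Lemmas 4.2 and 4.4, an escort procedure may lag a bounded number of blocks behind the current cut. In particular, it suffices for it to work at cuts with bounded gaps, and its gates may arrive with bounded delay.

## 5 Threads

In this section and the next, fix measures $(r_X,n_X)$ and $(r_Y,n_Y)$ with all four entries positive. We assume that Theorem 3.5 holds, for all parameters, in the following two cases.

- **(IX)** $X$ has measure $(r_X,n_X-1)$ and $Y$ has measure $(r_Y,n_Y)$.
- **(IY)** $Y$ has measure $(r_Y,n_Y-1)$ and $X$ has any measure.

**Definition 5.1 (Threads).** A *thread* for a side $Z$ of measure $(r,n)$ chooses a pattern $\theta_i$ of rank $r$ in the gate of each zone $i$, located at a cut $c_i$, subject to the following condition. The composite block from $c_i$ to $c_{i+1}$ has been queried with the set $S$ of names pinned in $\theta_i$ and $\theta_{i+1}$. Its answer contains an edge of $Z$ whose ends match $\theta_i$ and $\theta_{i+1}$ and whose unpinned registers hold no name in $S^+$.

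The answers that witness a thread become part of the instance. They count as given, and all later answers are intersected with them.

The unpinned names in the witnessing edge can be chosen fresh. So (O) gives:

> **(T)** If $(p,q)$ is an edge of the other side in the witnessing answer, then the composite relation relates $\mathrm{tp}(\theta_i,p)$ to $\mathrm{tp}(\theta_{i+1},q)$.

Call a state $p$ of the other side at $c_i$ *released* if $\mathrm{tp}(\theta_i,p)$ is good, and *held* otherwise. By (T), a surviving run that is released at $c_i$ is released at all later $c_{i'}$. The held states form a box over the names pinned in $\theta_i$.

A set $D$ *confines* $Z$ at $c_i$ if every surviving run that matches $\theta_i$ there holds a name of $D$ in an unpinned register. Refining $\theta_i$ by $D$ then gives a *reduced gate*, which all surviving runs pass and which has at most $n-1$ patterns of rank $r$. Our source of confining sets is the following observation.

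> **(C)** If $p$ matches $\theta_i$, the state $p'$ is held, and $\mathrm{tp}(p,p')$ is good, then an unpinned register of $p$ holds a name of $p'$.

Indeed, otherwise $\mathrm{tp}(p,p')=\mathrm{tp}(\theta_i,p')$.

Suppose that we run an escort procedure whose guide is the side other than $Z$, and whose filter at $c_i$ always answers with the held states. By (E) and (C), the names in its queries to this filter confine $Z$. If it declares extinction instead, then all surviving runs of the other side are released from then on.

For the rest of this section, $Y$ has a thread, and $X$ has a thread $(\theta_i)$, at cuts $c_i$, that was found after the thread of $Y$. Write $\theta_i'$ for the pattern of the thread of $Y$ at $c_i$. The edge witnessing the step from $\theta_i$ to $\theta_{i+1}$ comes from a path all of whose edges satisfy (T) for the thread of $Y$. Choosing its unpinned names fresh, we obtain:

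> **(T′)** The composite relation relates $\mathrm{tp}(\theta_i,\theta_i')$ to $\mathrm{tp}(\theta_{i+1},\theta_{i+1}')$.

Call $i$ *late* if $\mathrm{tp}(\theta_i,\theta'_i)$ is good, and *early* otherwise. By (T′), the early indices form an initial segment.

If $p'$ matches $\theta_i'$ and its unpinned registers hold no name pinned in $\theta_i$, then $\mathrm{tp}(\theta_i,p')=\mathrm{tp}(\theta_i,\theta_i')$. This gives the following, and the same with the sides exchanged.

> **(C′)** The names pinned in $\theta_i$ confine the released runs of $Y$ at early indices $i$, and the held runs of $Y$ at late indices $i$.

The next lemma is the core of the proof.

**Lemma 5.2 (Mutual confinement).** *There is an online procedure that, at each $c_i$ in turn, does one of two things. It either outputs bounded sets confining $X$ and $Y$ at $c_i$, or it stops and announces a side all of whose surviving runs are released.*

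*Proof.* We interleave two escort procedures, each supplying gates to the other.

The procedure $\Pi_X$ has guide $X$. It uses the reduced gates of $X$ and the given gates of $Y$. Its filter at $c_i$ answers with the held states of $X$, and its other filters are trivial. It exists by (IX). By Remark 4.5, it can work at $c_i$ when only the reduced gates of zones before $i$ are known.

The procedure $\Pi_Y$ has guide $Y$. Its cuts are the $c_i$, and its blocks are the composites between them. It uses the reduced gates of $Y$, and its filter answers with the held states of $Y$. In place of $X$ it has the side $X^{k+1}$, with trivial gates, whose states are $(k+1)$-tuples of states of $X$. Types are related if they are related in each component, and the oracle answers with $X(S)^{k+1}$ and $Y(S)$. Property (O) is inherited componentwise. The procedure exists by (IY).

At stage $i$ we proceed as follows.

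1. Advance $\Pi_X$ to $c_i$. If it declares extinction, announce $X$. Otherwise its queries to the filter confine $Y$ at $c_i$.

2. Pass the resulting reduced gate to $\Pi_Y$, and advance it to $c_i$. If it declares extinction, announce $Y$.

3. Otherwise, consider the paths of $X$ that obey all answers of the composite blocks obtained for $\Pi_Y$. Let $\Theta$ be the set of their last states that match $\theta_i$. Any $k+1$ members of $\Theta$ form the last state of a surviving run of $X^{k+1}$. By (E), they have a common held partner $p'$. By (C), each of them holds a name of $p'$ in an unpinned register.

   Since $p'$ has at most $k$ names, no $k+1$ members of $\Theta$ have pairwise disjoint sets of unpinned names. The unpinned names of a maximal disjoint family thus form a set $D$ of size at most $k^2$ that meets the unpinned names of every member of $\Theta$.

   The set $\Theta$ is a box over a stored set $T$. Replacing names outside $T$ with fresh ones shows that $D\cap T$ has the same property as $D$. So the procedure can find such a set among the subsets of $T$. This set confines $X$ at $c_i$.

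The bounds are not circular. The reduced gates of $X$ have at most $\ell+k^3$ patterns, whatever the two procedures do. This fixes the parameters, and hence the bounds, of $\Pi_X$. Those in turn bound the reduced gates of $Y$, which fixes the parameters of $\Pi_Y$. ∎

By (C′), an announced side remains confined at all further early indices. Hence *one of the sides is confined at all early indices*, and this side can be taken to be $X$ unless $Y$ is announced.

A box over $T$ *admits* a pattern, with pinned names in $T$, if it contains the matching states whose unpinned registers hold no name in $T$. If it does not, then every matching state in the box holds a name of $T$ in an unpinned register. An escort procedure *along a thread* only has to work at the cuts $c_i$. If the thread belongs to the guide, it only has to work while the filter's answer to the names pinned in $\theta_i$ admits $\theta_i$. Under this condition, every released state has a partner, obtained by filling $\theta_i$ with fresh names.

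**Lemma 5.3.** *Instances with both threads have a separation procedure, and an escort procedure with guide $X$ along the thread of $X$.*

*Proof.* Let $i_0$ be the first late index, if there is one.

1. *Separation.* By Lemma 5.2, one side is confined at all $i<i_0$. For $i\ge i_0$, the type $\mathrm{tp}(\theta_i,\theta'_i)$ is good, so it does not lead to the end type. These indices are therefore early in the reversed instance, for which (T) and (T′) hold as well. Applying Lemma 5.2 from right to left confines one side at all $i\ge i_0$.

   Consider either of the two parts, with its reduced gates. If $X$ is confined there, then (IX) applies. If $Y$ is confined there, then (IY) applies to the composite blocks between the cuts $c_i$. In both cases Lemma 4.3 turns the part into a block. What remains is an instance of bounded length, to which Lemma 4.2 applies.

2. *Escort.* Released states of $Y$ have partners on the thread. It remains to serve the runs of $Y$ that are held at the current $c_i$, and hence at all earlier ones. Run Lemma 5.2 on the early indices. If it announces $Y$, then there are no such runs from that point on.

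   Otherwise we obtain reduced gates for $X$ at all early indices. By (IX) and Remark 4.5, this gives an escort procedure that works up to and including the cut $c_{i_0}$. At late indices, the held runs of $Y$ pass reduced gates by (C′). So (IY) gives escort procedures for the composite blocks between $c_{i_0},c_{i_0+1},\dots$, with any start block. Combine these by Lemma 4.4. ∎

## 6 Removing the Threads

We cut an arbitrary instance at the places where threads end. At such a place we will find a smaller gate, but it may be spread over two zones. This is why the zones of $X$ may have several cuts. For $Y$, we move the gate back to a single cut by giving $X$ more registers.

**Lemma 6.1.** *A block can be split into two blocks, whose composite relation is contained in the original one, with the following property. The states of $Y$ at the middle cut are tagged copies of its states at the two ends, and a surviving run of $Y$ may use either copy.*

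*Proof.* The states of $X$ at the middle cut are edges $(p,q)$ of the block. The *relevant part* of a middle type is the type of the state of $Y$ with $p$ if it is a left copy, and with $q$ if it is a right copy.

For left copies, the first relation preserves the relevant part and the second applies $h$. For right copies, the first applies $h$ and the second preserves the relevant part. The composite is contained in $h$.

To answer $S$, query the original block. For each $(p,q)\in X(S)$, include the edge from $p$ to $(p,q)$ in the first block and the edge from $(p,q)$ to $q$ in the second. For $Y$, include the edges of $Y(S)$ in the half that applies $h$, and identity edges in the other half. Close these sets to boxes over $S^+$. Property (O) follows from (O) for the original block, since the type of states that meet within $S$ depends only on their $S$-patterns. ∎

**Lemma 6.2.** *Fix a guide and a side $Z$. If $Z=X$, consider only instances in which $Y$ has a thread. Suppose that the instances considered have a separation procedure and an escort procedure along the thread whenever $Z$ has a thread. Then all of them have separation and escort procedures.*

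*Proof.* Let $(r,n)$ be the measure of $Z$.

1. *Finding threads.* Read the zones of $Z$ from left to right. Start a thread with the first pattern of rank $r$ in the first gate. When the next gate arrives, make the query of Definition 5.1 for each of its patterns of rank $r$, and continue with the first pattern for which the query succeeds. In three situations we end the thread, declare one or two zones to be a *window*, and start afresh after the window.

   (a) The gate in which we are to start has no pattern of rank $r$. The window is its zone, with the same gate.

   (b) The thread cannot be continued from $\theta_i$. The window consists of zones $i$ and $i+1$. Let $D$ collect the names in the answers to the failed queries. The new gate is the union of the two gates, with $\theta_i$ and all patterns of rank $r$ in gate $i+1$ refined by $D$. Suppose that a surviving run matches $\theta_i$ and then a pattern of rank $r$ in gate $i+1$. Since the corresponding query failed, the run holds a name of $D$ in an unpinned register of one of the two patterns. So all surviving runs pass the new gate.

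   (c) This case concerns only the escort task with guide $Z$. Let $\theta_i$ be the last pattern of the thread. By Lemmas 4.2 and 4.4, the boundedly many blocks after $c_i$ and the current filter provide a filter at $c_i$, whose answers all surviving guide runs obey. We query it with the names pinned in $\theta_i$. If at any time the answer fails to admit $\theta_i$, then its names confine $Z$ at $c_i$. The window is zone $i$, with the reduced gate.

   In all cases, the gate of the window has bounded size and at most $n-1$ patterns of rank $r$.

2. *The coarse instance.* The zones between consecutive windows carry a thread. By the hypothesis, Remark 4.5 and Lemma 4.3, we can replace each such stretch by one block.

   If $Z=X$, take the windows as the zones of $X$, and keep the gates of $Y$ at the remaining cuts. Then (IX) applies.

   If $Z=Y$, apply Lemma 6.1 to the block inside each window with two cuts, and move the gate to the middle cut. Keep only the cuts that now carry window gates, compose the blocks between them, and give $X$ trivial gates. Then (IY) applies.

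   In both cases, surviving runs induce surviving runs of the coarse instance, and reachability of types there implies reachability in the original instance.

3. *Separation.* Group the final stretch into a block as well, and apply the separation procedure of the coarse instance.

4. *Escort.* Run an escort procedure $\Pi$ on the coarse instance, up to the last cut $s$ of the latest window. Apply Lemma 4.4 at $s$. As inner procedures, use the escort procedures along the current thread, extended to the current cut by Remark 4.5. If $Z$ is the guide, they share the filter at $c_i$ from (c), and its answer admits $\theta_i$, since otherwise a new window would have been declared. Before the first window, use the procedure along the thread directly.

   When a new window is declared, abandon the inner procedures and pass the new coarse blocks to $\Pi$. Each block lies in boundedly many of the intervals on which inner procedures run, so all bounds are maintained. ∎

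*Proof of Theorem 3.5.* We use lexicographic induction on $(r_Y,n_Y,r_X,n_X)$, proving the claim for all parameters at once. If $r_X=0$ or $r_Y=0$, then Lemma 4.2 applies. A side of measure $(r,0)$ with $r>0$ also has measure $(r-1,\ell)$. In the remaining case, (IX) and (IY) hold by induction, and we argue in three steps.

1. By Lemma 5.3 and Lemma 6.2 for $Z=X$, instances in which $Y$ has a thread have a separation procedure and an escort procedure with guide $X$.

2. These instances also have an escort procedure with guide $Y$ along the thread. To obtain it, run the procedure of step 1 with a filter that answers with the held states of $X$. By (C), it confines $Y$ at every cut until it declares extinction. Up to that point, pass the reduced gates of $Y$ to an escort procedure with guide $Y$ given by (IY), which uses the actual filter. From that point on, all surviving runs of $X$ are released, and have partners on the thread.

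3. Apply Lemma 6.2 for $Z=Y$, with either guide.

Each step builds a procedure effectively from finitely many procedures supplied by the induction. ∎

## 7 Complementation and Separation

We now view each letter of a data word as a block. By adding end markers, we may assume that each automaton has one initial and one final state, both without registers. This preserves unambiguity.

Let $A$ and $A'$ be register automata, forming the sides $X$ and $Y$, with trivial gates. The block of a letter $a$ is defined as follows.

- Its relation contains $(\mathrm{tp}(p,p'),\mathrm{tp}(q,q'))$ whenever $A$ has a transition from $p$ to $q$ and $A'$ has a transition from $p'$ to $q'$ on a common letter in the orbit of $a$.
- It answers $S$ with the set $S^+$ consisting of $S$ and the names in $a$, and with the least boxes over $S^+$ containing the transitions on $a$.

To check (O), take two edges in these boxes that meet within $S$, and choose actual transitions with the same $S^+$-patterns. By equivariance, we can rename the names of the second transition outside $S^+$ to be fresh for the first. The two transitions then have the same types as the given edges.

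Every actual run survives all queries. Moreover, every good type is realized by a pair of runs on *some* common word. This follows by induction, since two pairs of automaton states with the same type differ by a permutation of names. A procedure on these blocks is a machine in the sense of Section 2.

**Theorem 7.1.** *If $L(A)\cap L(A')=\emptyset$, then one can construct a machine that accepts all words in $L(A)$ and rejects all words in $L(A')$.*

*Proof.* By disjointness, the end type is not good. Run the separation procedure, and accept if no run of $Y$ survives. On a word in $L(A')$, some run of $Y$ survives. On a word in $L(A)$, some run of $X$ survives, so no run of $Y$ does. ∎

**Theorem 7.2.** *For every unambiguous register automaton $A$, one can construct a machine that accepts $L(A)$.*

*Proof.* Let $Y$ be $A$. Let $X$ be $A$ with a flag that is initially down, can be raised once, and must be up at the end. Define blocks as above, with two changes for steps that raise the flag.

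- The relation includes such a step only for pairs of transitions whose targets are different states of $A$.
- The answer to $S$ includes such an edge only if its target holds a name outside $S$.

Property (O) still holds: if the two targets meet within $S$ and one holds a name outside $S$, then they differ. If the end type were good, then some word would have two different accepting runs. So the separation procedure applies.

If no run of $Y$ survives, reject. Otherwise no run of $X$ survives. Let $D_j$ be the union of the queries to the block that ends at cut $j$. An accepting run of $A$ holds only names in $D_j$ at each cut $j$, since otherwise raising the flag there would give a surviving run of $X$. There are boundedly many states with names in $D_j$. One further pass, computing which of them are reachable through such states, decides acceptance. ∎

Theorem 1.1 follows from Theorems 7.1 and 7.2 by Lemma 2.2. Since intersection preserves unambiguity, we also obtain the following.

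**Corollary 7.3.** *The languages of unambiguous register automata are effectively closed under all Boolean operations.*

We conclude with an application to data trees over a finite ranked signature, using top-down register tree automata with guessing. The *Strahler number* of a leaf is $0$. That of an inner node is the maximum over its children, plus one if this maximum is attained more than once. Let $T_s$ be the set of data trees of Strahler number at most $s$.

**Corollary 7.4.** *For every $s$ and every unambiguous register tree automaton $A$, the language $T_s\setminus L(A)$ has an unambiguous register tree automaton. If $A$ and $A'$ are register tree automata with disjoint languages, then some unambiguous register tree automaton accepts all of $L(A)\cap T_s$ and nothing in $L(A')$.*

*Proof.* Encode a tree in $T_s$ by listing its nodes in preorder, except that the first child of maximal Strahler number is visited last. Annotate each inner node with the index of that child. Descending to any other child lowers the Strahler number. So a word automaton can simulate a tree automaton using a stack of pending states of bounded height. Each annotated word encodes at most one tree, and runs correspond bijectively, so unambiguity and disjointness are preserved. Apply Theorem 1.1 to the word automata.

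Conversely, a tree automaton simulates a word automaton on the encodings of trees in $T_s$. Its state at a node consists of the Strahler number and the states of the word automaton before and after the factor that encodes the subtree. Again runs correspond bijectively. ∎

The separation statement applies in particular to regular nominal tree automata under local freshness semantics, which form a subclass of register tree automata [17].

## 8 Conclusions

We have proved Colcombet's complementation and separation conjectures for register automata over names with equality. Unambiguous register automata thus form a Boolean algebra of data languages that allows guessing and any number of registers. Each of these languages can be evaluated deterministically with boundedly many visits to each position.

The construction is effective, but we claim no useful bound on its size. For deciding inclusion, the known direct algorithms [3] remain preferable, and the true cost of complementation is left open. The proof uses equality through the fact that fresh names relate to a given state in only one way. It uses the linear order of positions when cutting at the ends of threads. We therefore make no claim about ordered names or about trees of unbounded Strahler number.
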